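\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbf B}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fdim}{\dim_{\rm F}}
\newcommand{\fcdim}{\dim_{\rm FC}}

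\begin{document}

\title{Fourier dimension for badly approximable matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bad_{m,n}$ be the set of badly approximable $m\times n$ matrices. We prove that
$$\fdim\Bad_{m,n}=\frac{2mn}{m+n}\quad\text{whenever }\max(m,n)\ge9\min(m,n).$$
For all $m,n\ge2$ we show that the same formula holds up to an additive error smaller than $4$, even for the compact Fourier dimension. In particular, the Fourier dimension of the badly approximable $n\times n$ matrices lies between $n-2$ and $n$.
\end{abstract}

\maketitle

\section{Introduction}

For a non-increasing function $\psi$, let $W_{m,n}(\psi)$ be the set of real $m\times n$ matrices $x$ such that $\|xq\|\le\psi(|q|)$ for infinitely many $q\in\Z^n$. Here $\|\cdot\|$ is the distance to the nearest integer vector. By Dirichlet's theorem, every matrix is approximable to order $|q|^{-n/m}$. The matrices for which this is the exact order, up to a constant, form the set
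$$\Bad_{m,n}=\Big\{x:\ \inf_{q\in\Z^n\setminus\{0\}}|q|^{n/m}\|xq\|>0\Big\}$$
of \emph{badly approximable} matrices. It is Lebesgue null, and Schmidt \cite{Sch} showed that its Hausdorff dimension is $mn$. We ask how fast the Fourier transform of a measure on this set can decay.

\begin{definition}[\cite{EPS}]
The \emph{Fourier dimension} $\fdim E$ of a Borel set $E\subset\R^d$ is the supremum of the $s\in[0,d]$ for which some probability measure $\mu$ with $\mu(E)=1$ satisfies $|\widehat\mu(\xi)|\ll(1+|\xi|)^{-s/2}$. If $\supp\mu$ is required to be a compact subset of $E$, one obtains the \emph{compact Fourier dimension} $\fcdim E$.
\end{definition}

Above the Dirichlet exponent the picture is clear. The work of Kaufman \cite{K81}, Hambrook and Yu \cite{HY}, and Cai and Hambrook \cite{CH} determines the Fourier dimension of $W_{m,n}(\psi)$. He, Li and Wang \cite{HLW} recently did the same for the exact approximation set $\operatorname{Exact}_{m,n}(\psi)=W_{m,n}(\psi)\setminus\bigcup_{c<1}W_{m,n}(c\psi)$. If $\tau$ is the lower order of $1/\psi$, then
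\begin{equation}\label{eq:known}
\fdim\operatorname{Exact}_{m,n}(\psi)=\fdim W_{m,n}(\psi)=\frac{2n}{1+\tau}\qquad(\tau>n/m).
\end{equation}
At $\tau=n/m$, this formula suggests the value $2mn/(m+n)$ for $\Bad_{m,n}$. However, the measures behind \eqref{eq:known} are built along a very sparse sequence of scales, and the proof in \cite{HLW} needs the sets to be avoided to have summable measure. For $\Bad_{m,n}$, a fixed proportion of the mass must be removed at every scale.

Much less is known at this endpoint. Kaufman \cite{K80} used continued fractions to prove $\fcdim\Bad_{1,1}>0$. His method was developed in \cite{QR,JS,CZZ}; see \cite{BKS,LS} for recent work on the Fourier decay of dynamically defined measures. Hambrook and Yu \cite{HY} proved the upper bound $\fcdim\Bad_{m,1}\le2m/(m+1)$. We know of no matching lower bound in the published literature. Our main result confirms the predicted value for a positive proportion of all pairs $(m,n)$.

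\begin{theorem}\label{t1}
If $\max(m,n)\ge9\min(m,n)$, then
$$\fdim\Bad_{m,n}=\frac{2mn}{m+n}.$$
\end{theorem}

For the other shapes, including square matrices, we determine both dimensions up to a bounded error.

\begin{theorem}\label{t2}
For all $m\ge n\ge2$,
$$\frac{2mn}{m+n}-4<\frac{2(m-1)(n-1)^2}{n(m+n-2)}\le\fcdim\Bad_{m,n}\le\fdim\Bad_{m,n}\le\frac{2mn}{m+n}.$$
The same bounds hold for $\Bad_{n,m}$. For $m=n$ the lower bound equals $n-2+1/n$.
\end{theorem}

\begin{remark}
We do not obtain the exact value when $\max(m,n)<9\min(m,n)$. In particular, we do not decide whether $\Bad_{1,1}$ is a Salem set, a question recorded in \cite{CZZ}.
\end{remark}

\begin{remark}
We outline the method. Starting from the construction of bounded orbits by Kleinbock and Margulis \cite{KM}, we build a measure $\mu$ on $\Bad_{m,n}$ with independent ``digits'' in $\mathrm{SL}_{m+n}(\Z)$. As in Kaufman's argument \cite{K80}, an integral against $\mu$ is bounded by the $L^2$ norm of an oscillatory sum. We reduce this norm to a count of integer matrices whose columns can be counted separately. This proves Theorem~\ref{t2}.

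When $m\ge9n$, the same count gives the optimal decay, except at frequencies close to rank one matrices whose column direction is rational of small height. We do not prove optimal decay for $\mu$ there. Instead we show that the offending part of $\mu$ is dominated by an explicit function with small mass and optimal decay. It can therefore be cancelled by \emph{adding} a small positive density, which is afterwards moved onto $\Bad_{m,n}$ by iteration. The freedom offered by non-compact supports was pointed out in \cite{EPS} and is used, in a different way, in \cite{HLW}.
\end{remark}

\subsection{Organization}
Section~\ref{s:pre} contains the upper bound and the construction of $\mu$. In Section~\ref{s:aux} we prove a large sieve inequality and deduce Theorem~\ref{t2}. Section~\ref{s:key} gives the sharp estimates, and Section~\ref{s:con} completes the proof of Theorem~\ref{t1}.

\section{Preliminaries}\label{s:pre}

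\subsection{Notation}
By Khintchine's transference principle, transposition maps $\Bad_{m,n}$ onto $\Bad_{n,m}$. So we assume $m\ge n$, and put
$$k=m+n,\qquad d=mn,\qquad\rho=n/k,\qquad\Bad=\Bad_{m,n}.$$
From now on norms are Euclidean. We identify $m\times n$ matrices with $\R^d$, and write $\langle\xi,x\rangle=\operatorname{tr}(\xi^\top x)$ and $e(t)=e^{2\pi it}$. Lebesgue measure is denoted by $\cL$.

The set $\Bad$ is invariant under rational translations. We may work on $\T^d$: if the Fourier coefficients of a measure on $\T^d$ are $O(|\xi|^{-\alpha})$, then its periodic lift, multiplied by a smooth bump function, has the same decay on $\R^d$.

Let $G=\mathrm{SL}_k(\R)$ and $\Gamma=\mathrm{SL}_k(\Z)$. A block matrix $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in G$ acts by $gz=(Az+B)(Cz+D)^{-1}$, where this is defined. The elements
$$U_x=\begin{pmatrix}I_m&-x\\0&I_n\end{pmatrix},\qquad\sigma_M=\begin{pmatrix}M^{\rho}I_m&0\\0&M^{\rho-1}I_n\end{pmatrix}$$
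act by $z\mapsto z-x$ and $z\mapsto Mz$. By Dani's correspondence \cite{Dani}, $x\in\Bad$ if and only if $\{\sigma_MU_x\Gamma:M\ge1\}$ is bounded in $G/\Gamma$.

The element $P_{g,M}(z)=\sigma_MU_{gz}\,g\,U_z^{-1}$ fixes $0$, so it has the form $\left(\begin{smallmatrix}h&0\\\kappa&\tilde h\end{smallmatrix}\right)$. Directly from the definition,
\begin{align}
g(z+y)&=gz+M^{-1}hy(\tilde h+\kappa y)^{-1},\label{eq:local}\\
P_{gg',MM'}(z)&=\sigma_{M'}P_{g,M}(g'z)\sigma_{M'}^{-1}\cdot P_{g',M'}(z).\label{eq:cocycle}
\end{align}
Conjugation by $\sigma_{M'}$ divides $\kappa$ by $M'$ and leaves $h,\tilde h$ unchanged.

We regard $(j,r)\in\R^m\times\R^n$ as a row vector. If $(j,r)g=(j_*,r_*)$ and $x=gz$, then
\begin{equation}\label{eq:covector}
(j_*,\ r_*+z^\top j_*)=M^{-\rho}\big(j,\ M(r+x^\top j)\big)P_{g,M}(z).
\end{equation}

We use three standard facts from the geometry of numbers; see \cite[Chapter~3]{TV} and \cite[Chapter~VIII]{Cas}. Let $\cK\subset\R^k$ be a symmetric convex body with successive minima $\lambda_i$ and polar body $\cK^\circ$.
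\begin{enumerate}[(G1)]
\item For $t\ge1$, any translate of $t\cK$ contains $\ll t^k\,\#(\cK\cap\Z^k)$ integer points.
\item $\#(\cK\cap\Z^k)\asymp\prod_i\max(1,\lambda_i^{-1})$.
\item $\#(\cK\cap\Z^k)\asymp\operatorname{vol}(\cK)\,\#(\cK^\circ\cap\Z^k)$.
\end{enumerate}
The third follows from the second by Minkowski's second theorem and Mahler's duality.

\subsection{The upper bound}
For $n=1$ and compact supports, the following is due to Hambrook and Yu \cite{HY}. See also \cite{DJ} for the link between Fourier decay and equidistribution.

\begin{proposition}\label{p:upper}
For all $m,n$ we have $\fdim\Bad\le2d/k$.
\end{proposition}

\begin{proof}
Otherwise there is a probability measure $\lambda$ on $\T^d$ with $\lambda(\Bad)=1$ and $|\widehat\lambda(\xi)|\ll|\xi|^{-\alpha}$, where $d/k<\alpha<n$. For $\varphi\in C_c^\infty(\R^k)$, put $S_N(x)=\sum_{v\in\Z^k\setminus\{0\}}\varphi(\sigma_NU_xv)$. We claim that for every smooth $f$,
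\begin{equation}\label{eq:siegel}
\int fS_N\dif\lambda\longrightarrow\int f\dif\lambda\int\varphi\qquad(N\to\infty).
\end{equation}
Write $v=(p,q)$. The terms with $q=0$ vanish for large $N$. For $q\ne0$, apply Poisson summation in $p$, with dual variable $j$. The terms with $j=0$ form a Riemann sum for the limit. Since $f\lambda$ has the same decay as $\lambda$, the other terms contribute
$$\ll N^{-d/k}\sum_{0<|q|\ll N^{1-\rho}}\ \sum_{j\ne0}(1+N^{-\rho}|j|)^{-2m}(|j||q|)^{-\alpha}\ll N^{d/k-\alpha}.$$
This proves \eqref{eq:siegel}.

Let $Z_r(x)$ count the non-zero vectors of length at most $r\le1$ in $\sigma_NU_x\Z^k$. By \eqref{eq:siegel}, $\limsup_N\int Z_r\dif\lambda\ll r^k$. The last minimum of a unimodular lattice is $\gg1$, so (G2) gives $Z_1\ll r^{1-k}(1+Z_r)$. Hence
$$\limsup_N\int_VZ_1\dif\lambda\ll r\qquad\text{whenever }\lambda(V)\le r^k.$$
Choose a compact set $K$ of uniformly badly approximable matrices with $\lambda(K)>0$. Choose $0\le\varphi\le1$, not identically zero, supported so near the origin that $S_N\le Z_1$, and $S_N=0$ on $K$, for all $N\ge1$. Finally take a smooth $f$ with $\mathbf 1_K\le f\le1$ and $\lambda(\supp f\setminus K)\le r^k$. Then \eqref{eq:siegel} gives $\lambda(K)\int\varphi\ll r$, which is false for small $r$.
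\end{proof}

\subsection{Digits and scales}
Let $\B=[-3,3]^d$. Fix $\delta>0$ sufficiently small in terms of $m,n$, and let $\ve>0$ be arbitrarily small.

\begin{proposition}\label{p:digits}
There are finite sets $\cA_l\subset\Gamma$ and numbers $b_l\ge2$, for $l\ge1$, with the following properties, where $M_l=b_1\cdots b_l$ and $M_0=1$.
\begin{enumerate}[\upshape(1)]
\item $\log b_{l+1}=o(\log M_l)$ and $\#\cA_l\ge b_l^{d-\ve}$. The sets $\gamma\B$, $\gamma\in\cA_l$, are disjoint subsets of $[-2,2]^d$.
\item For $\gamma\in\cA_{l+1}\cdots\cA_{l'}$ and $z\in\B$, we have $P_\gamma(z):=P_{\gamma,M_{l'}/M_l}(z)=I+O(\delta)$.
\item Every point of $\bigcap_l\cA_1\cdots\cA_l\B$ is badly approximable.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cU$ be the open $\delta$-ball about $I$ in $G$. Expanding horospheres equidistribute in $G/\Gamma$, uniformly for base points in a compact set \cite[\S2]{KM}. So there is $c>0$ such that, for all large $b$ and all $g\in\cU$,
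$$\cL\{s\in[0,1]^d:\sigma_bU_sg\in\cU\Gamma\}\ge c.$$
Fix $b$ so large that these sets contain $b^{d-\ve/2}$ points which are $10/b$-separated in the supremum norm.

Iterate this $L$ times and put $s=\sum_{i\le L}b^{1-i}s_i$. For each $g\in\cU$ we obtain at least $b^{(d-\ve/2)L}$ points $s\in[0,1+2/b]^d$, which are $8b^{-L}$-separated and have two properties. First, $\sigma_{b^L}U_sg\gamma_s\in\cU$ for some $\gamma_s\in\Gamma$. Secondly,
\begin{equation}\label{eq:bounded}
\sigma_{b^i}U_sg\Gamma\ \text{ lies in a fixed compact set for }0\le i\le L.
\end{equation}

Let $l_0$ be large and $g_0=I$. Given $g_{l-1}\in\cU$, apply the above with $g=g_{l-1}$ and $L=l+l_0$, and put $b_l=b^L$. We can cover $\cU$ by $O(L^{2k^2})$ balls of radius $L^{-2}$. So there is $g_l\in\cU$ such that at least $b_l^{d-\ve}$ of the points $s$ satisfy
$$\sigma_{b_l}U_sg_{l-1}\gamma_s=c_sg_l,\qquad c_s=I+O(L^{-2}).$$
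Let $\cA_l$ consist of these $\gamma_s$. The element $\phi=g_{l-1}\gamma_sg_l^{-1}$ acts by $z\mapsto s+b_l^{-1}(c_sz)$, which gives (1).

Moreover $P_{\phi,b_l}(z)=P_{c_s,1}(z)=I+O(L^{-2})$ on $[-4,4]^d$. A product $\gamma_{l+1}\cdots\gamma_{l'}$ equals $g_l^{-1}\phi_{l+1}\cdots\phi_{l'}g_{l'}$. So (2) follows from \eqref{eq:cocycle}, once $\sum_{L>l_0}L^{-2}<\delta$.

For (3), write the point as $x=\phi_1\cdots\phi_{l-1}y$, where $y=s+O(1/b_l)$ and $s$ corresponds to the $l$-th digit. Then $\sigma_{M_{l-1}}U_x\Gamma=PU_{y-s}U_sg_{l-1}\Gamma$, with $P$ bounded and block lower triangular. For $0\le i\le L$, the conjugates of $P$ and $U_{y-s}$ by $\sigma_{b^i}$ are bounded. By \eqref{eq:bounded}, the whole trajectory of $x$ is bounded.
\end{proof}

We call the numbers $M=M_l$ \emph{scales}. Put $\Gamma_M=\cA_1\cdots\cA_l$, and call the sets $\gamma\B$, $\gamma\in\Gamma_M$, the \emph{cells} of scale $M$. Choose digits $\gamma_i\in\cA_i$ independently and uniformly, and let $\nu_M$ be the law of $\lim_{l'\to\infty}\gamma_{l+1}\cdots\gamma_{l'}0$. Then $\mu:=\nu_1$ is supported on a compact subset of $\Bad$. For $\cI\subset\Gamma_M$ put
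$$\mu_\cI=\frac1{\#\Gamma_M}\sum_{\gamma\in\cI}\gamma_*\nu_M,\qquad\text{so that }\mu=\mu_{\Gamma_M}.$$
We write $h_\gamma(z)$ for the upper left block of $P_\gamma(z)$.

From now on, $N$ is a large frequency parameter. We write $X\lesssim Y$ if $X\ll N^{C\ve}Y$, where $C$ depends only on $m,n$ and the implied constant may depend on $\ve$ and $\mu$. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. A quantity is \emph{negligible} if it is $O_A(N^{-A})$ for every $A$.

Every number in $[1,N^3]$ lies within a factor $N^{o(1)}$ of the next scale. By \eqref{eq:local}, the cells of scale $M$ have diameter $\asymp1/M$ and volume $\asymp M^{-d}$. They are disjoint, and the same is true if the first few digits are omitted. Hence
\begin{equation}\label{eq:frost}
\nu_M(B(x,r))\lesssim r^d\qquad(M\le N,\ r\ge N^{-2}).
\end{equation}

\section{Auxiliary estimates}\label{s:aux}

In this section $m\ge2$, $M\le N$ is a scale, and $R=N/M$. We are given a unit vector $a\in\R^m$ and a subspace $E\subset\R^m$. For $\gamma,\gamma'\in\Gamma_M$ and $z\in\B$, write
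\begin{equation}\label{eq:match}
\gamma\sim_z\gamma'\quad\text{if}\quad\dist\big(h_\gamma(z)^\top a,\ h_{\gamma'}(z)^\top E\big)\le N^\ve/R.
\end{equation}

\subsection{A large sieve inequality}

\begin{lemma}\label{l:sieve}
Let $\cI\subset\Gamma_M$, let $\zeta\in\R^n$ be a unit vector, and let $F(x)=\int e(\langle\xi,x\rangle)\dif\varpi(\xi)$, where $\varpi$ has total variation $O(N^d)$. Suppose that every $\xi\in\supp\varpi$ satisfies
$$|\xi|\asymp|\xi\zeta|\asymp N,\qquad\dist(\xi\zeta,\R a)\ll M,$$
with constants depending only on $m,n$. Suppose also that one of the following holds:
\begin{enumerate}[\upshape(i)]
\item all columns of all $\xi\in\supp\varpi$ lie within $O(M)$ of $E$;
\item $\zeta$ is the last basis vector, $E=\R a$, and all $\gamma\in\cI$ have the same last row.
\end{enumerate}
Then, up to a negligible error,
$$\Big|\int F\dif\mu_\cI\Big|^2\lesssim M^{-2d}\int_\B\ \sum_{\gamma,\gamma'\in\cI,\ \gamma\sim_z\gamma'}|F(\gamma z)F(\gamma'z)|\dif z.$$
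\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be smooth, supported in $\B$ and equal to $1$ on $[-2,2]^d$. Put $\Phi=\chi\sum_{\gamma\in\cI}F\circ\gamma$. By \eqref{eq:local}, the derivatives of $\Phi$ of order $i$ are $O_i(N^{2d}R^i)$. So, up to a negligible error, $\int\Phi\dif\nu_M$ is unchanged when $\nu_M$ is smoothly truncated to frequencies $\ll N^\ve R$. The truncated measure has density $\lesssim1$ by \eqref{eq:frost}. Therefore $|\int F\dif\mu_\cI|^2\lesssim M^{-2d}\int|\Phi|^2$, up to a negligible error.

Expand the square, fix $\gamma,\gamma'$, and put $g=\gamma'\gamma^{-1}$. After the substitution $x=\gamma z$, the corresponding term becomes
$$M^d\int\chi_\gamma(x)F(x)\overline{F(gx)}\dif x,$$
where $\chi_\gamma$ is supported in $\gamma\B$ and its derivatives of order $i$ are $O_i(M^i)$. Foliate $\R^d$ by the translates of $\{v\zeta^\top:v\perp a\}$. It suffices to show that the integral over a leaf is negligible if the leaf contains a point $x=\gamma z$, $z\in\B$, with $\gamma\not\sim_z\gamma'$.

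For such a point, write $P_{\gamma'}(z)P_\gamma(z)^{-1}=\left(\begin{smallmatrix}h&0\\\kappa&\tilde h\end{smallmatrix}\right)=I+O(\delta)$. Then
\begin{equation}\label{eq:g}
U_{gx}\,g\,U_x^{-1}=\begin{pmatrix}h&0\\M\kappa&\tilde h\end{pmatrix},\qquad h=h_{\gamma'}(z)h_\gamma(z)^{-1}.
\end{equation}
With $\zeta'=(\tilde h^{-1})^\top\zeta$, this gives
$$g(x+v\zeta^\top)=gx+M^{-1}(hv')\zeta'^\top,\qquad v'=\frac{Mv}{1+M\zeta'^\top\kappa v}.$$
Only $|v|\ll1/M$ matters, and $\delta$ is small, so $v'\in a^\perp$ is a coordinate on the relevant part of the leaf. In this coordinate, $\chi_\gamma$ and each exponential making up $F(x+v\zeta^\top)$ have bounded derivatives of all orders, because $\dist(\xi\zeta,\R a)\ll M$.

On the other hand, an exponential in $F\circ g$ has the linear phase $M^{-1}(h^\top\xi\zeta')\cdot v'$, up to a constant. We have $|\xi\zeta'|\asymp N$, since $\zeta'=\zeta+O(\delta)$. We also have $\dist(\xi\zeta',E)\ll M$. This is clear in case (i). In case (ii) the last row of $g$, and hence of the matrix in \eqref{eq:g}, is $(0,\dots,0,1)$, so $\zeta'=\zeta$.

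Since $\gamma\not\sim_z\gamma'$, we have $\dist(a,h^\top E)\gg N^\ve/R$. So the component of $M^{-1}h^\top\xi\zeta'$ in $a^\perp$ has length $\gg N^\ve$. Repeated integration by parts completes the proof.
\end{proof}

\subsection{Counting}
Define the $\Z^d$-periodic function
$$\cN(x)=\#\big\{(p,q)\in\Z^m\times\Z^n:\ |q|\le M,\ |p-xq|\le1,\ |a\cdot(p-xq)|\le1/R\big\}.$$
Let $\cN'(x)$ count those of the above pairs which have $q_n=0$.

\begin{lemma}\label{l:count}
Let $\gamma\in\Gamma_M$, $z\in\B$ and $x=\gamma z$.
\begin{enumerate}[\upshape(1)]
\item If $\dim E\le n$, then $\#\{\gamma':\gamma\sim_z\gamma'\}\lesssim M^d\,(\cN(x)/M^n)^{m-n}$.
\item If $E=\R a$, then $\lesssim M^{n-1}\cN'(x)^{m-1}$ of these $\gamma'$ have the same last row as $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(p_i,q_i)$, $1\le i\le m$, be the first $m$ columns of $\gamma\gamma'^{-1}$. They determine $\gamma'$ up to $O(1)$ possibilities. Indeed, if $\gamma''$ gives the same columns, then $\gamma''\gamma'^{-1}$ fixes the first $m$ basis vectors. Formula \eqref{eq:g} for this element then has $\kappa=0$, so it is an integer matrix with bounded entries.

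By \eqref{eq:g} applied to $\gamma\gamma'^{-1}$, we have $|q_i|\ll M$, and $p_i-xq_i$ is the $i$-th column of $h_\gamma(z)h_{\gamma'}(z)^{-1}$. So $|p_i-xq_i|\ll1$, and $\gamma\sim_z\gamma'$ implies that the vector $\big(a\cdot(p_i-xq_i)\big)_{i\le m}$ lies within $O(N^\ve/R)$ of $E$.

In (1), enlarge $E$ to dimension $n$. On $E$, some $n$ coordinates determine the others linearly, with bounded coefficients. Each of the corresponding $n$ columns has $O(M^n)$ choices. Once they are chosen, each other column has $\lesssim\cN(x)$ choices by (G1).

In (2), the last entry of every $q_i$ vanishes. One column has $O(M^{n-1})$ choices, and then each other column has $\lesssim\cN'(x)$ choices.
\end{proof}

\begin{remark}\label{r:shift}
The same proof applies to $\cA_{l+1}\cdots\cA_{l'}$, with $M=M_{l'}/M_l$ and any $R\ge1$. It also allows $N^{C\ve}$ in place of $N^\ve$ in \eqref{eq:match}.
\end{remark}

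\begin{lemma}\label{l:tail}
If $n\ge2$ and $M^{n-1}\lesssim R$, then $\cL\{x\in\T^d:\cN'(x)\ge\lambda\}\lesssim\lambda^{1-n}$ for all $\lambda\ge1$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large. Suppose $\cN'(x)\ge\lambda$, and let $Q\subset\Z^{n-1}$ be the set of $q$ which occur, so that $\#Q\gg\lambda$. Choose $q^{(1)},\dots,q^{(s)}\in Q-Q$ successively, each a shortest vector linearly independent of the previous ones, with $s$ maximal. Put $L_i=|q^{(i)}|$ and $L_{s+1}=3M$.

A subset of $Q$ of diameter less than $L_{i+1}$ lies in an affine space of dimension $i$. It therefore splits into $\ll(L_{i+1}/L_i)^i$ sets of diameter less than $L_i$. Subsets of diameter less than $L_1$ are single points. Hence $\lambda\ll M^s/(L_1\cdots L_s)$.

Each $xq^{(i)}$ lies in a fixed subset of $\T^m$ of measure $O(1/R)$. For given independent vectors $q^{(i)}$, the points $xq^{(i)}$ are independent and uniformly distributed, so this has probability $O(R^{-s})$. There are $\lesssim(M^s/\lambda)^{n-1}$ tuples with $L_1\cdots L_s\ll M^s/\lambda$, and the lemma follows.
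\end{proof}

\subsection{Proof of Theorem~\ref{t2}}
Let $\xi\in\Z^d$ and $N=|\xi|$. We suppose that the last column of $\xi$ is the longest; the other columns are treated in the same way, using the corresponding rows of $\gamma$. Let $a$ be the direction of this column. Take $M\approx N^{1/n}$, so that $R\approx M^{n-1}$.

For dyadic $\lambda\ge1$, let $Y_\lambda=\{\lambda\le\cN'<2\lambda\}$. There are $O(\log N)$ non-empty such sets, and they do not depend on the last column of $x$. Let $\theta\ge0$ be a Schwartz function of integral $1$ with spectrum in the ball of radius $1/2$. Put $\theta_N=N^d\theta(N\,\cdot)$ and
$$F_\lambda(x)=e(-\langle\xi,x\rangle)\,(\mathbf 1_{Y_\lambda}*\theta_N)(x),\qquad\text{so that }\widehat\mu(\xi)=\sum_\lambda\int F_\lambda\dif\mu.$$
By \eqref{eq:frost} and Lemma~\ref{l:tail},
\begin{equation}\label{eq:triv}
\Big|\int F_\lambda\dif\mu\Big|\lesssim\lambda^{1-n}.
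\end{equation}

All frequencies of $F_\lambda$ have the same last column as $-\xi$. By (G1), $\cN'(x+y)\ll(1+N|y|)^k\cN'(x)$. So $F_\lambda(x)$ is negligible unless $\cN'(x)\lesssim\lambda$.

The last row of $\gamma=U_{\gamma z}^{-1}\sigma_M^{-1}P_\gamma(z)U_z$ has size $O(M^{m/k})$, so it takes $O(M^m)$ values. Split $\Gamma_M$ according to this row, and apply the Cauchy--Schwarz inequality, Lemma~\ref{l:sieve}(ii) and Lemma~\ref{l:count}(2). Since $\sum_\gamma\int_\B|F_\lambda(\gamma z)|\dif z\ll M^d\cL(Y_\lambda)$, we get
\begin{equation}\label{eq:nontriv}
\Big|\int F_\lambda\dif\mu\Big|^2\lesssim M^m\cdot M^{-2d}\cdot M^d\cL(Y_\lambda)\cdot M^{n-1}\lambda^{m-1}+N^{-2d}\lesssim R^{1-m}\lambda^{m-n}.
\end{equation}
Use \eqref{eq:nontriv} for $\lambda\le R^{(m-1)/(k-2)}$ and \eqref{eq:triv} otherwise. This gives
$$|\widehat\mu(\xi)|\lesssim R^{-(m-1)(n-1)/(k-2)},\qquad R\approx|\xi|^{(n-1)/n}.$$
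Letting $\ve\to0$ proves the lower bound. The upper bound is Proposition~\ref{p:upper}. Finally, the number $D=2(m-1)(n-1)/(k-2)$ satisfies $2d/k-D\le2$ and $D/n<2$, which gives the first inequality of the theorem. \qed

\section{Key estimates}\label{s:key}

From now on $m\ge9n$, so $\rho\le1/10$. Put
$$J_0=N^\rho,\qquad\beta=N^{-d/k},\qquad J_1=J_0^{4/3}\le N^{2/15},\qquad T=N^{7/10}.$$
Thus $\beta$ is the decay we aim for. Note that
\begin{equation}\label{eq:beta}
\beta=J_0^{-m}=(J_0/N)^n,\qquad\beta^2=N^{-n}J_0^{n-m}.
\end{equation}

\subsection{A mean value estimate}
Given $a,M,R$, let $j^\perp$ be the component of $j\in\R^m$ orthogonal to $a$. Define the \emph{height} of $(j,r)\in\R^k$ at $x$ by
$$H_x(j,r)=\max\big(|j|,\ R|j^\perp|,\ MR\,|r+x^\top j|\big).$$
Let $H_1(x)\le\dots\le H_k(x)$ be the successive minima of this norm on $\Z^k$. Let $s(x)$ be the number of minima which are at most $R$, and put
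$$J(x)=R\prod_{i\le s(x)}\frac{H_i(x)}R.$$
The body defining $\cN(x)$ has volume $\asymp M^n/R$, and its polar is comparable to $\{H_x\le R\}$. By (G2) and (G3),
\begin{equation}\label{eq:NJ}
\cN(x)\asymp M^n/J(x).
\end{equation}

\begin{lemma}\label{l:mean}
Let $N^{9/16}\le M\lesssim T$ and $R=N/M$. Let $F$ satisfy the hypotheses of Lemma~\ref{l:sieve}\textup{(i)} with $\dim E\le n$. Suppose that $|F|\ll1$, and that $F(x)$ is negligible unless $H_1(x)\gtrsim J_1$. Then $|\int F\dif\mu|\lesssim\beta$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of points $x$ in the cells of scale $M$ with $H_1(x)\gtrsim J_1$. By Lemmas~\ref{l:sieve} and \ref{l:count} and \eqref{eq:NJ}, it suffices to prove
\begin{equation}\label{eq:mean}
\int_YJ(x)^{n-m}\dif x\lesssim\beta^2.
\end{equation}
The points with $s(x)=0$ contribute $\ll R^{-8n}\lesssim N^{-2n}\le\beta^2$.

Let $s=s(x)\ge1$, and let $(j_i,r_i)$, $i\le s$, be independent integer vectors attaining the minima. We claim that the $j_i$ are independent. They have length at most $R$ and lie within distance $1$ of a line, so all their minors are $O(R)$. If they were dependent, there would be a non-trivial integer relation $\sum c_ij_i=0$ with $c_i\ll R$. Then
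$$\Big|\sum c_ir_i\Big|=\Big|\sum c_i(r_i+x^\top j_i)\Big|\ll R/M=o(1),$$
so $\sum c_ir_i=0$ as well, a contradiction.

Restrict each $H_i(x)$ to a dyadic range $H_i\asymp X_i$. There are $O(X_i)$ choices for $j_i$. The events $\|x^\top j_i\|\ll X_i/N$ are independent and have probability $\ll(X_i/N)^n$. Since $\prod_{i\le s}H_i=R^{s-1}J(x)$ and $R^{n+1}N^{-n}=RM^{-n}$, we obtain
\begin{equation}\label{eq:tail}
\cL\{x\in\T^d:s(x)=s,\ J(x)\le J\}\lesssim(RM^{-n})^{s-1}J^{n+1}N^{-n}.
\end{equation}

If $x\in Y$ and $s=1$, then $J(x)=H_1(x)\gtrsim J_1$. By \eqref{eq:tail}, these points contribute $\lesssim N^{-n}J_1^{3n-m}$. This is at most $\beta^2$ by \eqref{eq:beta}, because $\frac43(m-3n)\ge m-n$.

Now let $s\ge2$ and $x\in\gamma\B$. The vector $(j_i,M(r_i+x^\top j_i))$ has length $\ll H_i$ and lies within $O(H_i/R)$ of the line $\R(a,0)$. So the exterior product of these $s$ vectors has norm $\ll J(x)$. The vectors $(j_i,r_i)\gamma$ are integral and independent, so \eqref{eq:covector} gives $1\ll M^{-s\rho}J(x)$. Thus $J(x)\gg M^{2\rho}$. By \eqref{eq:tail}, the contribution of these points, divided by $\beta^2$, is
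$$\lesssim RM^{-n}M^{-2\rho(m-3n)}J_0^{m-n}=RM^{-n(3-8\rho)}N^{n(1-2\rho)}\le N^{\frac7{16}-n(\frac{11}{16}-\frac52\rho)}\le1.$$
This proves \eqref{eq:mean}.
\end{proof}

\subsection{Non-resonant frequencies}
Let $\cJ$ contain one vector from each pair $\pm j$ of primitive vectors in $\Z^m$ with $|j|\le J_1$. For $j\in\cJ$, let $\xi^{\perp j}$ be the matrix obtained by projecting the columns of $\xi$ onto the orthogonal complement of $j$.

Distinct lines $\R j$ make angles $\ge J_1^{-2}\ge N^{-4/15}$, whereas $T/N=N^{-3/10}$. Hence the sets
\begin{equation}\label{eq:plates}
\Pi_j=\{\xi:\ N/4\le|\xi|\le4N,\ |\xi^{\perp j}|\le4T\},\qquad j\in\cJ,
\end{equation}
are pairwise disjoint.

\begin{lemma}\label{l:generic}
If $N/2\le|\xi|\le2N$ and $|\xi^{\perp j}|>T$ for all $j\in\cJ$, then $|\widehat\mu(\xi)|\lesssim\beta$.
\end{lemma}

\begin{proof}
Let $M$ be the least scale $\ge N^{9/16}$. Since $\frac9{16}+\frac2{15}<\frac7{10}$, we have $MJ_1=o(T)$. Let $Z$ be the set of unit vectors within distance $1/2$ of a unit vector maximizing $|\xi\zeta|$. Then $|\xi\zeta|\asymp N$ on $Z$.

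Suppose that for every $\zeta\in Z$ there is a non-zero integer vector $j$ with $|j|\le J_1$ and $\dist(j,\R\xi\zeta)\le J_1/R$. We may take $j\in\cJ$, and then $\dist(\xi\zeta,\R j)\ll MJ_1=o(T)$. The set $Z$ is connected and the lines $\R j$ are well separated, so $j$ does not depend on $\zeta$. By linearity $|\xi^{\perp j}|=o(T)$, contrary to the hypothesis.

So for some $\zeta\in Z$ there is no such $j$. With $a=\xi\zeta/|\xi\zeta|$, we then have $H_1(x)\ge J_1$ for all $x$. Apply Lemma~\ref{l:mean} to $F(x)=e(-\langle\xi,x\rangle)$, taking $E$ to be the column space of $\xi$.
\end{proof}

\subsection{Resonant frequencies}
Fix a smooth function $\varrho\ge0$ supported in $[1/2,2]$ with $\sum_{i\in\Z}\varrho(2^{-i}t)=1$ for $t>0$. Fix also a smooth function $0\le\chi_0\le1$ which equals $1$ on $[0,1]$ and vanishes beyond $2$. For $j\in\cJ$, define a real kernel $K_j$ on $\R^d$ by
$$\widehat{K_j}(\xi)=\varrho(|\xi|/N)\,\chi_0(|\xi^{\perp j}|/T).$$
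With $a=j/|j|$, integration by parts gives
\begin{equation}\label{eq:kernel}
|K_j(x)|\ll_AN^nT^{d-n}\big(1+N|x^\top a|+T|x|\big)^{-A}.
\end{equation}
Let $f_j$ be the periodization of $K_j*\mu$. We measure how close $x^\top j$ is to a rational vector by
$$D_j(x)=\min_{\ell\ge1}\max\big(\ell|j|,\ N\|\ell x^\top j\|\big),$$
where $\ell$ runs over the integers. Clearly
\begin{equation}\label{eq:D}
D_j(x+y)\le(1+N|y^\top a|)\,D_j(x).
\end{equation}

\begin{proposition}\label{p:key}
For every $j\in\cJ$, the following hold.
\begin{enumerate}[\upshape(1)]
\item $\int_{\{x\in\T^d:\,D_j(x)>J_1\}}|f_j(x)|\dif x\lesssim\beta$.
\item If $D_j(x_0)\le J_1$, then $|f_j(x_0)|\lesssim(1+D_j(x_0)/J_0)^{-n-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By a smooth partition of unity in $\xi/|\xi|$, split $K_j$ into $n$ kernels $K$. Each satisfies \eqref{eq:kernel} and has $|\xi\zeta|\asymp N$ on its spectrum for some basis vector $\zeta$. We treat one such $K$. Its spectrum satisfies the hypotheses of Lemma~\ref{l:sieve}(i) with $E=\R a$, for every scale $M\ge T$.

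\smallskip
(1) The integral in question equals $\int F\dif\mu$, where $F(x)=\int K(y-x)\varsigma(y)\dif y$ for a periodic function $\varsigma$ with $|\varsigma|\le\mathbf 1_{D_j>J_1}$. This $F$ is a bounded trigonometric polynomial. By \eqref{eq:kernel} and \eqref{eq:D}, $F(x)$ is negligible unless $D_j(x)\gtrsim J_1$.

Let $M$ be the least scale $\ge T$, and consider a non-zero integer vector $(j',r)$. Its height at $x$ is at least $N$ if $j'=0$. It is at least $D_j(x)$ if $j'$ is a non-zero multiple of $j$. Otherwise it is at least $R/|j|\gtrsim N^{1/6}\ge J_1$. So Lemma~\ref{l:mean} applies.

\smallskip
(2) Only $O(1)$ integer translates of $x_0$ matter. So it suffices to bound $\int F\dif\mu$ for $F(x)=K(x_0-x)$, with $x_0$ bounded. Put $D=D_j(x_0)$ and $t=D/J_0\le N^{1/30}$. The integral is $\lesssim1$ by \eqref{eq:frost}, so we may assume $t\ge N^{C_1\ve}$ for a large $C_1=C_1(m,n)$. The function $F$ is negligible outside
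$$S=\{x:\ |(x-x_0)^\top a|\le N^{\ve-1},\ |x-x_0|\le N^\ve/T\}.$$

The idea is to freeze all but the last few digits, so that every loss is a power of $t$ rather than of $N$. Let $M'$ be the least scale $\ge N/t^9$; note that $M'\ge T$. Put
$$N_*=N/M'\approx t^9,\qquad X=D/M'^\rho\approx t^{1+9\rho}\le t^2.$$
Let $M$ be the least scale $\ge N/X$, and put $R=N/M\approx X$ and $M_*=M/M'=N_*/R$. There are $\lesssim(M'/T)^{d-n}$ cells $\gamma_0\B$ of scale $M'$ which meet $S$. Fix one of them. It suffices to show that its contribution is
\begin{equation}\label{eq:goal}
\lesssim(T/M')^{d-n}\,t^{-n-1}.
\end{equation}

\smallskip
\noindent\textbf{Step 1: rescaling.} Let $S_*=\{y\in\B:\gamma_0y\in S\}$ and $w=(a,-x_0^\top a)$. Let $w_*=(a_*,c_*)$ be the positive multiple of $w\gamma_0$ with $|a_*|=1$. By \eqref{eq:covector}, the normalizing factor is $\asymp M'^\rho$, and every $y\in S_*$ satisfies
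\begin{equation}\label{eq:Sstar}
|c_*+y^\top a_*|\lesssim1/N_*,\qquad\dist\big(h_{\gamma_0}(y)^\top a,\R a_*\big)\lesssim1/N_*.
\end{equation}

Let $u=(\ell j,r)\in\Z^k$ attain the minimum $D$, so that $D=\max(\ell|j|,N|r+\ell x_0^\top j|)$. By minimality $u$ is primitive, and hence so is $u_*=u\gamma_0$. Since $u-\ell|j|w=(0,O(D/N))$, formula \eqref{eq:covector} gives
\begin{equation}\label{eq:ustar}
|u_*|\ll X,\qquad\dist(u_*,\R w_*)\ll X/N_*.
\end{equation}

Let $H_y^*$ and $J^*(y)$ be defined with $(a_*,M_*,R)$ in place of $(a,M,R)$. For $x\in S$ we have $\max(\ell|j|,N|r+\ell x^\top j|)\gtrsim D$. So \eqref{eq:covector} also gives
\begin{equation}\label{eq:height}
H_y^*(u_*)\gtrsim X\qquad(y\in S_*).
\end{equation}

The elements of $\Gamma_M$ beginning with $\gamma_0$ have the form $\gamma_0\gamma_1$. Call $\gamma_1$ \emph{exceptional} if there are $y\in\gamma_1\B\cap S_*$ and $u'=(j',r')\in\Z^k\setminus\Z u_*$ with $H_y^*(u')\le R$.

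\smallskip
\noindent\textbf{Step 2: exceptional cells.} For such $y$ and $u'$ we have $|j'|\le R$, $|j'^\perp|\le1$ and $|r'+y^\top j'|\le1/M_*$, where $\perp$ now refers to $a_*$. Together with \eqref{eq:Sstar}, this gives
$$|u'-(j'\cdot a_*)w_*|\lesssim|j'^\perp|+1/M_*.$$
In particular there are $\lesssim X$ possible vectors $u'$. By \eqref{eq:ustar},
$$1\le|u_*\wedge u'|\lesssim X|j'^\perp|+X^2/N_*.$$
Here $X^2/N_*\lesssim t^{-5}$ and $C_1$ is large, so $|j'^\perp|\gtrsim1/X$.

Every point $y'$ of $\gamma_1\B\cap S_*$ satisfies $|y'-y|\ll1/M_*$ and $|(y'-y)^\top a_*|\lesssim1/N_*$. Hence $|r'+y'^\top j'|\lesssim1/M_*$. So for a given $u'$, the vectors $y'^\top a_*$ and $y'^\top j'^\perp$ are confined to balls in $\R^n$ of radii $\lesssim1/N_*$ and $\lesssim1/M_*$ respectively. By \eqref{eq:frost}, the part of $S_*$ lying in exceptional cells has $\nu_{M'}$-measure
$$\lesssim X\cdot N_*^{-n}(X/M_*)^n\approx X^{2n+1}N_*^{-2n}\lesssim N_*^{-n}\,t^{2-5n}.$$
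Multiply this by $\|F\|_\infty\ll N^nT^{d-n}$ and by the weight $\lesssim M'^{-d}$ of $\gamma_0$. Since $2-5n\le-n-1$, the result satisfies \eqref{eq:goal}.

\smallskip
\noindent\textbf{Step 3: the other cells.} Apply Lemma~\ref{l:sieve} to the set $\cI$ of all $\gamma_0\gamma_1$ with $\gamma_1$ not exceptional. Only the terms with $\gamma_1z,\gamma_1'z\in S_*$ matter. By \eqref{eq:cocycle}, $h_{\gamma_0\gamma_1}(z)=h_{\gamma_0}(\gamma_1z)h_{\gamma_1}(z)$. So, by \eqref{eq:Sstar}, the relation $\gamma_0\gamma_1\sim_z\gamma_0\gamma_1'$ implies
$$\dist\big(h_{\gamma_1}(z)^\top a_*,\ \R h_{\gamma_1'}(z)^\top a_*\big)\lesssim1/R.$$
Since $\gamma_1$ is not exceptional, \eqref{eq:height} gives $J^*(\gamma_1z)=\min(R,H^*_{\gamma_1z}(u_*))\gtrsim X$. By Remark~\ref{r:shift} and \eqref{eq:NJ}, there are $\lesssim M_*^dX^{n-m}$ choices of $\gamma_1'$. Also $\sum_{\gamma_1}\cL\{z\in\B:\gamma_1z\in S_*\}\lesssim M_*^dN_*^{-n}$. Therefore
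$$\Big|\int F\dif\mu_\cI\Big|^2\lesssim M^{-2d}(N^nT^{d-n})^2M_*^{2d}N_*^{-n}X^{n-m}=(T/M')^{2(d-n)}N_*^nX^{n-m}.$$
Finally, $(1+9\rho)(m-n)=(m-n)+9n(1-2\rho)\ge15n$. So $N_*^nX^{n-m}\lesssim t^{-6n}$, and \eqref{eq:goal} follows.
\end{proof}

\section{Construction of the measure}\label{s:con}

\subsection{Choice of parameters}
Fix $0<\alpha<d/k$. Choose $0<\eta<\rho$ with $\alpha<d/k-2\eta$. Then choose $\ve$ so small that all the factors $N^{C\ve}$ below are at most $N^{\eta/2}$. We now regard $\mu$ as a measure on $\T^d$. For dyadic $N$, let $\mu_N$ be the trigonometric polynomial with coefficients $\varrho(|\xi|/N)\widehat\mu(\xi)$.

\subsection{A positive correction}

\begin{proposition}\label{p:corr}
For every large dyadic $N$ there is a trigonometric polynomial $\omega_N\ge0$ of degree $O(N)$ such that
$$\int\omega_N\dif\cL\lesssim N^{-\eta},\qquad|\widehat{\mu_N}(\xi)+\widehat{\omega_N}(\xi)|\lesssim\beta N^\eta\quad(\xi\ne0).$$
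\end{proposition}

\begin{proof}
For $j\in\cJ$, let $\widetilde K_j$ be a real kernel satisfying \eqref{eq:kernel} whose Fourier transform equals $1$ on $\supp\widehat{K_j}$ and is supported in $\Pi_j$. Put
$$F_j=\widetilde K_j*(f_j\mathbf 1_{D_j\le J_1}).$$
Since $f_j=\widetilde K_j*f_j$, Proposition~\ref{p:key}(1) shows that the Fourier coefficients of $f_j-F_j$ are $\lesssim\beta$. By Lemma~\ref{l:generic} and the disjointness of the sets \eqref{eq:plates},
\begin{equation}\label{eq:rest}
\text{all Fourier coefficients of }\ \mu_N-\sum_{j\in\cJ}F_j\ \text{ are }\lesssim\beta.
\end{equation}

Let $\vartheta\ge0$ be a Schwartz function on $\R^n$, with $\vartheta\ge1$ on the unit ball and $\widehat\vartheta$ compactly supported. Let $J$ run over the numbers $2^iJ_0\le N$ with $i\ge0$, and put
\begin{align*}
\Delta_j(x)&=\sum_J\Big(\frac{J_0}J\Big)^{n+1}\sum_{1\le\ell\le J/|j|}\ \sum_{r\in\Z^n}\vartheta\Big(\frac NJ(r+\ell x^\top j)\Big)\\
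&=\beta\sum_J\frac{J_0}J\sum_{1\le\ell\le J/|j|}\ \sum_{q\in\Z^n}\widehat\vartheta\Big(\frac{Jq}N\Big)e\big(\langle\ell jq^\top,x\rangle\big).
\end{align*}
The second line follows from Poisson summation and \eqref{eq:beta}.

The first line shows that $\Delta_j\gg(1+D_j/J_0)^{-n-1}$ wherever $D_j\le N/2$. So Proposition~\ref{p:key}(2), with \eqref{eq:kernel} and \eqref{eq:D}, gives
\begin{equation}\label{eq:major}
|F_j|\lesssim\Delta_j\quad\text{on }\T^d,\ \text{up to a negligible error}.
\end{equation}
The second line shows that $\Delta_j$ has degree $O(N)$ and that
\begin{equation}\label{eq:mass}
\int\Delta_j\dif\cL\lesssim\beta J_0/|j|.
\end{equation}

Let $\cJ_0=\{j\in\cJ:|j|\le J_0N^{-\eta}\}$. If $j\notin\cJ_0$, then \eqref{eq:major} and \eqref{eq:mass} show that the Fourier coefficients of $F_j$ are $\lesssim\beta N^\eta$. These $F_j$ have disjoint spectra. So by \eqref{eq:rest}, the same bound holds for the coefficients of $\mu_N-\sum_{j\in\cJ_0}F_j$.

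By \eqref{eq:major}, there is a number $\Lambda\lesssim1$ such that
$$\omega_N:=N^{-1}+\Lambda\sum_{j\in\cJ_0}\Delta_j-\sum_{j\in\cJ_0}F_j\ \ge\ 0.$$
Each $F_j$ has mean zero, so \eqref{eq:mass} gives
$$\int\omega_N\dif\cL\lesssim N^{-1}+\beta J_0(J_0N^{-\eta})^{m-1}\ll N^{-\eta}.$$
Finally, in a representation $\xi=\ell jq^\top\ne0$, the vector $j\in\cJ$ is determined by $\xi$, and $\ell$ divides all entries of $\xi$. By the divisor bound, the Fourier coefficients of $\sum_{j\in\cJ_0}\Delta_j$ at $\xi\neq0$ are $\lesssim\beta$. The proposition follows.
\end{proof}

\begin{remark}
Estimates \eqref{eq:rest}--\eqref{eq:mass} also give $|\widehat{\mu_N}(\xi)|\lesssim\beta J_0$. Hence $\fcdim\Bad_{m,n}\ge2n(m-1)/(m+n)$ for $m\ge9n$, which is within $1/5$ of the upper bound.
\end{remark}

\subsection{A replacement lemma}
For a finite signed measure $\lambda$ on $\T^d$, put
$$\|\lambda\|_\alpha=\sup_{\xi\in\Z^d}(1+|\xi|)^\alpha|\widehat\lambda(\xi)|.$$
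We identify functions with the corresponding absolutely continuous measures.

\begin{lemma}\label{l:replace}
Let $f\ge0$ be a trigonometric polynomial and let $c>0$. There are a finite positive measure $\pi$ carried by $\Bad$ and trigonometric polynomials $f^{(1)},f^{(2)},\ldots\ge0$ such that
$$\Big\|\pi+\sum_if^{(i)}-f\Big\|_\alpha\le c,\qquad\sum_i\int f^{(i)}\dif\cL\le\frac12\int f\dif\cL.$$
\end{lemma}

\begin{proof}
Put $\omega=\sum_{N\ge N_0}\omega_N$, where $N_0$ is so large that $\int\omega\dif\cL\le1$. Let $\lambda$ be the probability measure proportional to $\mu+\omega$. Only the terms with $N\gg|\xi|$ contribute to the coefficient at a large frequency $\xi$. So Proposition~\ref{p:corr} gives $|\widehat\lambda(\xi)|\ll|\xi|^{-d/k+2\eta}$.

For an integer $Q\ge1$, let $\lambda_Q$ be the average of the translates of $\lambda$ by $Q^{-1}\Z^d/\Z^d$. Then $\widehat{\lambda_Q}=\widehat\lambda\,\mathbf 1_{Q\Z^d}$, so $\|\lambda_Q-\cL\|_\alpha\to0$ as $Q\to\infty$. As in the stability lemma \cite[Lemma~4.1]{HLW}, the convolution formula gives
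$$\|f\lambda_Q-f\|_\alpha\le\|\lambda_Q-\cL\|_\alpha\sum_\xi(1+|\xi|)^\alpha|\widehat f(\xi)|\le c$$
for large $Q$.

The part of $f\lambda_Q$ which comes from $\mu$ is carried by $\Bad$, because $\Bad$ is invariant under rational translations. The part which comes from $\omega$ is a countable sum of non-negative trigonometric polynomials. When $Q$ exceeds the degree of $f$, its mass is $\int f\cdot\int\omega/(1+\int\omega)\le\frac12\int f$.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
Start with $\pi_0=0$ and the single polynomial $f=1$. At stage $s\ge1$, apply Lemma~\ref{l:replace} to each of the countably many polynomials left from the previous stage, with errors $c$ whose sum is at most $2^{-s-1}$.

This produces increasing positive measures $\pi_s$ carried by $\Bad$, and non-negative remainders $r_s$, such that
$$\int r_s\dif\cL\le2^{-s},\qquad\|\pi_s+r_s-\cL\|_\alpha\le\tfrac12.$$
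The masses of the $\pi_s$ are bounded, so $\pi_s$ converges in total variation to a measure $\pi$ carried by $\Bad$. Passing to the limit in each Fourier coefficient gives $\|\pi-\cL\|_\alpha\le1/2$. Thus $\pi\ne0$ and
$$|\widehat\pi(\xi)|\ll(1+|\xi|)^{-\alpha}.$$
Hence $\fdim\Bad\ge2\alpha$ for every $\alpha<d/k$. Together with Proposition~\ref{p:upper}, this proves the theorem. \qed

\end{document}
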